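\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dive}{div}

\title{Higher integrability for the gradient of solutions to the two-phase Stefan problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the temperature gradient in the two-phase Stefan problem is locally integrable to a power above the energy exponent, for diffusion of $p$-Laplace type with measurable coefficients and every $p\in[2,\infty)$. The proof combines supremum estimates on intrinsic cylinders with a multiscale Lyapunov functional, which shows that little heat is absorbed where one of the phases is thin.
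\end{abstract}

\maketitle

\section{Introduction}

This paper concerns phase transition problems whose prototype is the two-phase Stefan problem
\begin{equation}\label{eq:model}
\partial_t(u+\nu\chi)-\dive(|\nabla u|^{p-2}\nabla u)=0,\qquad \chi\in H(u),\qquad 2\le p<\infty .
\end{equation}
Here $u$ is the temperature, $\nu>0$ is the latent heat, and $H$ is the Heaviside graph: $H(s)=\{0\}$ for $s<0$, $H(0)=[0,1]$ and $H(s)=\{1\}$ for $s>0$. For $p=2$ this is the classical model for ice and water, and $\chi$ is the fraction of water.

The local theory of \eqref{eq:model} with rough coefficients has mostly dealt with the continuity of $u$. This goes back to \cite{CE,DB82} for $p=2$ and to \cite{U} for $p>2$. The general modulus of continuity is logarithmic \cite{BKU}, with improvements when $p$ is at least the dimension \cite{GLU}. Logarithms already occur in the melting of a ball of ice, where the gradient blows up \cite{HV,KW}. Gradient estimates beyond the energy estimate are available for the Laplacian. For example, $\partial_tu\in L^2_{loc}$ \cite{KM}, and in the related one-phase Hele-Shaw problem the gradient lies in $L^4$ \cite{MPQ,DP}. Such estimates use second derivatives or time derivatives and do not survive a measurable perturbation of the coefficients. For measurable coefficients we know of no gain over $\nabla u\in L^p_{loc}$, even when $p=2$ and $u\ge0$.

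Our main result is such a gain. It holds under the natural growth conditions of Section \ref{sec:solutions}, with no assumption on the free boundary or on the mushy region. We write $Q_r=(-r^p,r^p)\times B_r$.

\begin{theorem}\label{thm:main}
Given $n\ge1$, $p\ge2$ and $\Lambda\ge1$, there is $\epsilon=\epsilon(n,p,\Lambda)>0$ such that, for every $\nu>0$, every weak solution of \eqref{eq:structure}--\eqref{eq:stefan} satisfies $\nabla u\in L^{p+\epsilon}_{loc}$. If $u$ is a solution in $Q_{2R}$ with $|u|\le M$, then
\[
\fint_{Q_R}|\nabla u|^{p+\epsilon}\,dxdt\le \frac{C}{R^{p+\epsilon}},\qquad C=C(n,p,\Lambda,\nu,M).
\]
\end{theorem}

Results of this kind start with Meyers \cite{M} for elliptic equations and with Giaquinta and Struwe \cite{GiSt} for uniformly parabolic systems. Kinnunen and Lewis \cite{KL} treated $p$-parabolic systems by a stopping time argument on intrinsic cylinders. Gianazza and Schwarzacher \cite{GS1,GS2} treated the porous medium and fast diffusion equations, where the cylinders depend on the size of the solution. Trudinger's equation followed in \cite{BDKS,SS}, and more general doubly nonlinear systems in \cite{BDS}. Subcritical exponents are the subject of the recent papers \cite{BDGL,Li}. In all these works the time derivative falls on a power of $u$. The jump in \eqref{eq:model} formally corresponds to the power zero and is not covered.

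The difficulty caused by the jump is geometric. With $A_\pm=\pm\one_{\{\pm u>0\}}A(t,x,u,\nabla u)$, the two phases satisfy
\begin{equation}\label{eq:mu}
\partial_tu_\pm=\dive A_\pm-\mu_\pm,\qquad \nu\,\partial_t\chi=\mu_+-\mu_- .
\end{equation}
The measures $\mu_\pm\ge0$ record the heat flux through the two sides of the free boundary, and we put $\mu=\mu_++\mu_-$. Thus $u_+$ solves a Dirichlet problem in an unknown set. Higher integrability up to the boundary is available when the complement of the domain is uniformly thick \cite{KK}, whereas energy concentrates near small holes \cite{CM}. Melting produces small pieces of ice, so thickness cannot be assumed. We prove the following substitute.

\begin{theorem}\label{thm:flux}
There is $\beta=\beta(n,p,\Lambda)>0$ such that, if $u$ is a solution in $Q_{2R}$ with $|u|\le M$, then
\[
\int_{Q_R}\ \sup_{Q_r(z)}|u|\ d\mu(z)\le CR^n\Big(\frac rR\Big)^\beta,\qquad 0<r\le R,
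\]
with $C=C(n,p,\Lambda,\nu,M)$.
\end{theorem}

Summing over dyadic $r$ shows that $\sup_{Q_r(z)}|u|=O(r^{\beta/2})$ at $\mu$-almost every $z$. So the temperature is pointwise H\"older continuous at almost every point where the phase changes.

Our use of supremum estimates is related to an idea of Saari and Schwarzacher \cite{SS}. For a scalar equation, supremum estimates can be built into the choice of intrinsic cylinders, and they can remove an obstruction that energy estimates leave behind. In \cite{SS} the obstruction was an upper bound on $p$. Here it is the term $\mu(Q)\sup_Q|u|$ in the Caccioppoli inequality. We control it in Section \ref{sec:intrinsic} on cylinders adapted to the suprema of the two phases, and then run the stopping time argument of \cite{KL}. The new tool is the functional of Section \ref{sec:lyapunov}, a variant of the dyadic Hausdorff content that is almost monotone along the flow. We do not treat $p<2$ or general monotone graphs in place of $H$.

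\section{Preliminaries}

\subsection{Notation}
Points of $\R\times\R^n$ are written $z=(t,x)$, and $I_\tau(t)=(t-\tau,t+\tau)$. If $Q=I_\tau\times B_r$, then $2Q=I_{2\tau}\times B_{2r}$. The cylinder adapted to an amplitude $k>0$ is
\[
Q_r^k(z)=I_{k^{2-p}r^p}(t)\times B_r(x).
\]
It can only grow when $k$ decreases. The cylinders $Q_r(z)=Q^1_r(z)$ are the balls of the doubling metric $\max\{|x-y|,|t-s|^{1/p}\}$. We write $u_\pm=\max\{\pm u,0\}$, and suprema are essential.

The positive constants $c,C$ and the exponents $\gamma$ depend only on $n,p,\Lambda$ and may change between occurrences. A constant $C_M$ may also depend on $M$.

\subsection{Solutions}\label{sec:solutions}
Let $A$ be a Carath\'eodory vector field with
\begin{equation}\label{eq:structure}
A(t,x,u,\xi)\cdot\xi\ge\Lambda^{-1}|\xi|^p,\qquad |A(t,x,u,\xi)|\le\Lambda|\xi|^{p-1}.
\end{equation}
A weak solution in $I\times B$ is a function $u\in C(I;L^2_{loc}(B))\cap L^p_{loc}(I;W^{1,p}_{loc}(B))$ such that, for some measurable $\chi$,
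\begin{equation}\label{eq:stefan}
\partial_t(u+\nu\chi)=\dive A(t,x,u,\nabla u)\ \text{ in distributions},\qquad \chi\in H(u)\ \text{ a.e.}
\end{equation}
By the equation, $\chi$ has a representative that is weak$^*$ continuous in time, and we use it throughout. Then $\chi(t)\in H(u(t))$ a.e.\ in $B$ for every $t$.

The class of solutions is invariant under translations, under $u\mapsto u(r^pt,rx)$, and under the exchange of phases $(u,\chi)\mapsto(-u,1-\chi)$. Passing to $\nu^{-1}u(\nu^{2-p}t,x)$, \emph{we assume from now on that $\nu=1$}. Solutions are locally bounded by Lemma \ref{lem:sup} below. By scaling and covering, Theorems \ref{thm:flux} and \ref{thm:main} therefore reduce to the estimates
\begin{gather}
\int_{Q_2}\sup_{Q_r(z)}|u|\,d\mu(z)\le C_Mr^\beta\qquad(0<r\le1),\label{eq:goal1}\\
\int_{Q_1}|\nabla u|^{p+\epsilon}\le C_M\label{eq:goal2}
\end{gather}
for solutions in $Q_8$ with $|u|\le M$. We always take $M\ge1$.

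\subsection{Time derivative}
The following chain rule is well known, see \cite{AL}.

\begin{lemma}\label{lem:chain}
Let $\phi$ be convex on $[0,\infty)$ with $\phi'$ Lipschitz and $\phi(0)=\phi'(0)=0$. Then
\[
\partial_t\phi(u_\pm)=\dive\big(\phi'(u_\pm)A_\pm\big)-\phi''(u_\pm)A_\pm\cdot\nabla u_\pm .
\]
Moreover, \eqref{eq:mu} holds with Radon measures $\mu_\pm\ge0$.
\end{lemma}

\begin{proof}
Put $v=u+\chi$, so that $u_+=(v-1)_+$ and $u_-=v_-$. Then $\phi(u_\pm)$ is a convex function of $v$ with derivative $f=\pm\phi'(u_\pm)$. Hence the forward difference quotients in time satisfy
\[
f(t)\,\Delta_hv(t)\le\Delta_h\phi(u_\pm)(t)\le f(t+h)\,\Delta_hv(t).
\]
We have $\Delta_hv=\dive A_h$, where the Steklov averages $A_h$ converge to $A$ in $L^{p'}_{loc}$. Integrate against a test function $\varphi\ge0$. Both outer terms tend to $-\int A\cdot\nabla(f\varphi)$, which proves the formula.

Taking $\phi'(s)=\min\{s/\sigma,1\}$ and letting $\sigma\to0$ shows that $\mu_\pm:=\dive A_\pm-\partial_tu_\pm$ is a non-negative distribution. Since $A=A_+-A_-$ a.e., the formula for $\partial_t\chi$ follows from \eqref{eq:stefan}.
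\end{proof}

\subsection{Energy estimate}
Let $w=u_\pm$ and $k\ge0$. By Lemma \ref{lem:chain},
\begin{equation}\label{eq:energyid}
\tfrac12\partial_t(w-k)^2=\dive\big((w-k)A_\pm\big)-A_\pm\cdot\nabla w+k\mu_\pm .
\end{equation}
Testing with the $p$-th power of a cut-off function and using Young's inequality gives, for $Q=I_\tau\times B_r$,
\begin{equation}\label{eq:cacc}
\sup_{t\in I_\tau}\int_{B_r}|w(t)-k|^2+\int_Q|\nabla w|^p\le C\int_{2Q}\Big(\frac{|w-k|^p}{r^p}+\frac{|w-k|^2}{\tau}\Big)+Ck\,\mu(2Q).
\end{equation}
In particular,
\begin{equation}\label{eq:cacc0}
\fint_Q|\nabla w|^p\le C\Big(\frac{m^p}{r^p}+\frac{m^2}{\tau}\Big)\qquad\text{if } w\le m\text{ in }2Q .
\end{equation}
Testing \eqref{eq:mu} with a cut-off function and using \eqref{eq:cacc0}, we get
\begin{equation}\label{eq:mubound}
\mu(Q_r)\le CM^{p-1}r^n\qquad\text{if }|u|\le M\text{ in }Q_{4r}.
\end{equation}
Finally, for a test function $\eta=\eta(x)\ge0$ and $s<t$, \eqref{eq:mu} gives
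\begin{equation}\label{eq:slices}
\Big|\int\eta\,w(t)-\int\eta\,w(s)\Big|\le\Lambda\int_s^t\!\!\int|\nabla w|^{p-1}|\nabla\eta|+\int_{[s,t]\times\R^n}\eta\,d\mu .
\end{equation}

\subsection{Boundedness and positivity}
By \eqref{eq:mu}, $u_+$ and $u_-$ are subsolutions of $p$-parabolic equations with structure \eqref{eq:structure} and no latent heat. We quote two scalar results for such equations. The first is the supremum estimate on sub-intrinsic cylinders, which plays the role of Proposition 3.1 of \cite{SS}. For $p=2$ it is Moser's estimate.

\begin{lemma}[{\cite[Chapter V, Theorem 4.1]{DB93}}]\label{lem:sup}
There is $C_0=C_0(n,p,\Lambda)\ge1$ such that every subsolution $w\ge0$ in $Q_{2r}^k$ with $\fint_{Q^k_{2r}}w^p\le k^p$ satisfies $w\le C_0k$ in $Q_r^k$.
\end{lemma}

\begin{lemma}[{\cite[Chapter 4, Propositions 2.1 and 4.1]{DGV}}]\label{lem:exp}
For $\alpha\in(0,1)$ there are $\sigma\in(0,1)$, $T\ge1$ and $K\ge4T$, depending only on $n,p,\Lambda,\alpha$, with the following property. Let $V\ge0$ be a supersolution in $Q^k_{Kr}(t,x)$ and put $\tau=Tk^{2-p}r^p$. If
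\[
|\{V(s)\ge k\}\cap B_r(x)|\ge\alpha|B_r|\quad\text{for some }s\in[t-\tfrac74\tau,\,t-\tfrac54\tau],
\]
then $V\ge\sigma k$ in $Q^k_{r/2}(t,x)$.
\end{lemma}

The cited expansion of positivity gives $V\ge\sigma k$ in $(s+\tau,s+2\tau)\times B_r(x)$, and this set contains $Q^k_{r/2}(t,x)$. One can arrange $T\ge1$ by lowering $k$ if $p>2$, and by repeated application if $p=2$.

\section{Construction of a Lyapunov functional}\label{sec:lyapunov}

In this section we assume that $u\ge-1$. We measure the amount of ice by
\[
e=1-\chi+2u_- .
\]
Thus $0\le e\le3$, with $e\ge1$ on $\{u<0\}$ and $e=0$ on $\{u>0\}$. By \eqref{eq:mu},
\begin{equation}\label{eq:e}
\partial_te=2\dive A_--\mu .
\end{equation}
Fix the exponents
\[
a=1+\frac1{(n+1)p},\qquad q=a(p-1),\qquad\text{so that}\quad a\le q<p-\frac n{n+1}.
\]
Fix smooth functions with $\one_{B_2}\le\eta\le\one_{B_3}\le\omega\le\one_{B_4}$. Whenever $B_{4r}(x)$ is compactly contained in the spatial domain, set
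\begin{align*}
G_r(t,x)&=\int\omega(y)\,e(t,x+ry)\,dy+\Big(\int\eta(y)^2u_-(t,x+ry)^a\,dy\Big)^{1/a},\\
F_r(t,x)&=\frac1r\Big(\fint_{B_{4r}(x)}|\nabla u_-(t)|^q\Big)^{1/a}.
\end{align*}
The function $G_r$ is continuous and $0\le G_r\le C$. Write $P_rf(t,x)=\fint_{B_r(x)}f(t,y)\,dy$. Then
\begin{equation}\label{eq:PF}
P_rF_{r/4}\le4^{n+1}F_r .
\end{equation}
The differential inequalities below hold for each fixed $x$, as inequalities between measures in $t$. A function $f$ is identified with the measure $f\,dt$.

The first lemma says that a ball with little ice dissipates a large multiple of the flux in the ice at the next scale.

\begin{lemma}\label{lem:onescale}
There are $C_1\ge1$ and $\theta\in(0,1)$, depending only on $n,p,\Lambda$, such that
\[
\partial_tG_r+r^{-n}\mu\big(dt\times B_{3r}(x)\big)\le C_1F_r-4C_1\one_{\{G_r<\theta\}}P_rF_{r/4}.
\]
\end{lemma}

\begin{proof}
By scaling we take $r=1$ and $x=0$. Write $w=u_-$ and $X_i(t)=\|\nabla w(t)\|_{L^q(B_i)}$. Then $F_1=cX_4^{p-1}$ and $P_1F_{1/4}\le CX_2^{p-1}$. By \eqref{eq:e},
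\begin{equation}\label{eq:first}
\partial_t\int\omega e+\mu(dt\times B_3)\le CX_4^{p-1}.
\end{equation}
Put
\[
g(t)=\int\eta^2w^a,\qquad \mathcal E(t)=\int_{\{w>0\}}\eta^2w^{a-2}|\nabla w|^p.
\]
Apply Lemma \ref{lem:chain} with $\phi'(s)=a((s+\sigma)^{a-1}-\sigma^{a-1})$ and let $\sigma\to0$. By monotone convergence, $g$ is locally absolutely continuous and
\[
g'\le-c\,\mathcal E+C\int\eta\,w^{a-1}|\nabla w|^{p-1}\le-c\,\mathcal E+Cg^{1-1/a}X_4^{p-1}.
\]
The last step is H\"older's inequality, together with $a/(a-1)\ge2$. Differentiating $(g+\sigma)^{1/a}$ and letting $\sigma\to0$ yields
\begin{equation}\label{eq:second}
\partial_tg^{1/a}\le CX_4^{p-1}-c\,\mathcal E\,g^{1/a-1}\one_{\{g>0\}} .
\end{equation}

Consider a time at which $w\in W^{1,p}(B_4)$ and $G_1<\theta$. Then $|\{w>0\}\cap B_3|<\theta<|B_3|/2$. By the Sobolev--Poincar\'e and H\"older inequalities, and since $q\ge a$,
\[
\|w\|_{L^{q(n+1)/n}(B_3)}\le CX_4,\qquad g^{1/a}\le C\theta^{\frac1{a(n+1)}}X_4 .
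\]
The exponent $b=(2-a)q/(p-q)$ is at most $q(n+1)/n$. Another use of H\"older's inequality therefore gives
\[
X_2^p\le\mathcal E\Big(\int_{B_2}w^b\Big)^{(2-a)/b}\le C\,\mathcal E\,X_4^{2-a}.
\]
If $g>0$, then $X_4>0$ and we obtain
\[
\mathcal E\,g^{1/a-1}\ge c\,\theta^{-\frac{a-1}{a(n+1)}}\,X_2^p/X_4 .
\]
For every $L>0$ we have $L^{p'}X_2^p/X_4\ge LX_2^{p-1}-X_4^{p-1}$. So, given $L$, we can choose $\theta$ such that the term subtracted in \eqref{eq:second} is at least $LX_2^{p-1}-X_4^{p-1}$ at the times considered. This remains true if $g=0$, because then $X_2=0$.

Now add \eqref{eq:first} and \eqref{eq:second}. The resulting coefficient of $X_4^{p-1}$ does not depend on $L$. It determines $C_1$, after which we choose $L$ and then $\theta$.
\end{proof}

Fix $r_0>0$ and an integer $N\ge1$. Put $r_j=4^{-j}r_0$, and write $G_j,F_j,P_j$ for $G_{r_j},F_{r_j},P_{r_j}$. Let $\kappa=4^{-n-2}$. Starting from $Y_N=G_N$, define for $j=N-1,\dots,0$
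\begin{equation}\label{eq:Y}
Z_j=G_j+2P_jY_{j+1},\qquad Y_j=\kappa P_jY_{j+1}+\min\{Z_j,\theta\}.
\end{equation}
These functions are continuous, non-negative and bounded by $C$. Their values at $(t,x)$ depend only on $(u,\chi)(t)$ in $B_{4r_j}(x)$. Apart from the term with $\kappa$, this is the recursion that computes a Hausdorff content of codimension $1/2$. Accordingly, $Z_j\ge\theta$ will express that the ice is thick at scale $r_j$.

Put $\psi_j=\kappa+2\cdot\one_{\{Z_j<\theta\}}$. Define non-negative measures in $t$, depending on $x$, by
\[
D_N=r_N^{-n}\mu\big(dt\times B_{3r_N}(x)\big)+F_N,\qquad D_j=\psi_jP_jD_{j+1}.
\]

\begin{proposition}\label{prop:lyap}
We have $\partial_tY_j+D_j\le2C_1F_j$ for $0\le j\le N$, and $\partial_tZ_j\le CF_j$ for $0\le j<N$.
\end{proposition}

\begin{proof}
For $j=N$ this follows from Lemma \ref{lem:onescale}. Assume the first inequality for $j+1$. Lemma \ref{lem:onescale} and \eqref{eq:PF} give $\partial_tZ_j\le CF_j$. In particular, $t\mapsto Z_j(t,x)$ is continuous and locally of bounded variation, so that
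\[
\partial_t\min\{Z_j,\theta\}=\one_{\{Z_j<\theta\}}\partial_tZ_j .
\]
Since $\{Z_j<\theta\}\subset\{G_j<\theta\}$, Lemma \ref{lem:onescale} yields
\begin{align*}
\partial_tY_j+D_j&=\psi_jP_j(\partial_tY_{j+1}+D_{j+1})+\one_{\{Z_j<\theta\}}\partial_tG_j\\
&\le2C_1\kappa P_jF_{j+1}+\one_{\{Z_j<\theta\}}\big(4C_1P_jF_{j+1}+C_1F_j-4C_1P_jF_{j+1}\big).
\end{align*}
By \eqref{eq:PF} and the choice of $\kappa$, this is at most $2C_1F_j$.
\end{proof}

Thick ice may have very small measure. The next lemma shows that Sobolev functions still detect it.

\begin{lemma}\label{lem:thick}
For every $L\ge1$ there is $\alpha=\alpha(n,p,\Lambda,L)\in(0,1)$ with the following property. Suppose $Z_j(s,y)\ge\theta/2$ and put $B=B_{4r_j}(y)$. If $h\in W^{1,1}(B)$ satisfies
\[
0\le h\le1,\qquad h=1\ \text{a.e.\ on }\{e(s)>0\}\cap B,\qquad r_j\fint_B|\nabla h|\le L,
\]
then $\fint_Bh\ge\alpha$.
\end{lemma}

\begin{proof}
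After scaling and relabelling we have $j=0$, $r_0=1$ and $y=0$. We suppress the time $s$, put $\bar h=\fint_Bh$ and $g=1-h$, and set $Y_i=0$ for $i>N$. For $i\ge1$ let $B^i$ be the ball of radius $r_0+\dots+r_{i-1}$ about the origin. If $x\in B^i$, then $B_{r_i}(x)\subset B^{i+1}$ and $B_{4r_i}(x)\subset B_2$. Let $d_i(x)$ be the proportion of $B_{4r_i}(x)$ on which $e>0$. By the definitions,
\begin{equation}\label{eq:crude}
G_i\le Cd_i^{1/a},\qquad Y_i\le G_i+3P_iY_{i+1}.
\end{equation}

Since $g=0$ where $e>0$, and $a\le1+1/n$, the Sobolev--Poincar\'e inequality gives
\[
d_i(x)^{1/a}\fint_{B_{4r_i}(x)}g\le Cr_i\fint_{B_{4r_i}(x)}|\nabla g|.
\]
We also have
\[
\int_{B^i}\fint_{B_{4r_i}(x)}|g(x)-g(x')|\,dx'dx\le CLr_i .
\]
As $G_i$ and $Y_{i+1}$ are bounded, these two inequalities imply
\[
\int_{B^i}gG_i\le CLr_i,\qquad \int_{B^i}g\,P_iY_{i+1}\le\int_{B^{i+1}}gY_{i+1}+CLr_i .
\]
By \eqref{eq:crude}, for every $k\ge1$ we get $\int_{B^k}gY_k\le CL\sum_{i\ge k}3^{i-k}4^{-i}\le CL4^{-k}$. Hence
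\[
\int_{B^k}Y_k\le CL4^{-k}+C\bar h .
\]

On the scales $i<k$ we use instead that $|\{e>0\}\cap B|\le C\bar h$. By Jensen's inequality this gives $\int_{B^i}G_i\le C\bar h^{1/a}$, and also $G_0(0)\le C\bar h^{1/a}$. Iterating \eqref{eq:crude}, we find
\[
\frac\theta2\le Z_0(0)\le C3^k\bar h^{1/a}+CL\Big(\frac34\Big)^k .
\]
It remains to choose $k$ so that the last term is at most $\theta/4$.
\end{proof}

\section{Intrinsic cylinders}\label{sec:intrinsic}

We first consider cylinders in which the ice is only slightly below the melting temperature. Put
\[
\mathfrak m_r=\mu+r^{-1}|\nabla u_-|^{p-1}\,dxdt .
\]

\begin{proposition}\label{prop:basic}
There is $c_0=c_0(n,p,\Lambda)\in(0,1/2)$ with the following property. Suppose that
\begin{equation}\label{eq:gap}
0<\delta\le m\le1,\qquad m^{p-1}\le c_0\delta^{p-2},
\end{equation}
and that $u$ is a solution in $Q_R$ with $-m\le u\le M$. For $0<r\le R/2$, the open set
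\[
E=\Big\{z\in Q_{R/4}:\sup_{Q_r(z)}u>\delta\Big\}
\]
satisfies
\[
\mathfrak m_r(E)\le C\Big(\frac M\delta\Big)^\gamma R^n\Big(\frac rR\Big)^{1/2}.
\]
\end{proposition}

\begin{proof}
We take $R=1$. Let $L=L(n,p,\Lambda)$ be the constant in \eqref{eq:L} below, and let $\alpha$ be given by Lemma \ref{lem:thick}. Let $\sigma,T,K$ be given by Lemma \ref{lem:exp} for the proportion $2^{-n}\alpha$, and put $r_0=1/(24K)$. If $r>r_0/4$, the claim follows from \eqref{eq:cacc0} and \eqref{eq:mubound}. Otherwise choose $N\ge1$ with $r\le r_N<4r$ and form the functions \eqref{eq:Y}.

Let $z=(t,x)\in Q_{1/4}$. We call an index $j<N$ \emph{thick at $z$} if $Z_j(t,y)\ge\theta$ for some $y\in B_{2r_j}(x)$.

\smallskip
\emph{Step 1: a thick index reduces the supremum.} Let $j$ be thick at $z$, and let $\rho=6r_j$ and $k\ge\delta/2$. We claim that
\begin{equation}\label{eq:decay}
u\le2k\ \text{ in }Q^k_{K\rho}(z)\subset Q_1\quad\Longrightarrow\quad u\le(2-\sigma)k\ \text{ in }Q^k_{\rho/2}(z).
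\end{equation}
Put $\tau=Tk^{2-p}\rho^p$ and $Q=I_{2\tau}(t)\times B_\rho(x)$. Then $2Q\subset Q^k_{K\rho}(z)$ and $B_{4r_j}(y)\subset B_\rho(x)$. Write $\Theta=\tau/\rho^p$. By H\"older's inequality and \eqref{eq:cacc0} for $u_-\le m\le1$,
\[
\int_{t-2\tau}^tF_j(s,y)\,ds\le C\frac\tau\rho\Big(\frac{m^p}{\rho^p}+\frac{m^2}\tau\Big)^{\frac{p-1}p}\le C\big(\Theta m^{p-1}+(\Theta m^{p-1})^{1/p}\big).
\]
By \eqref{eq:gap} we have $\Theta m^{p-1}\le2^pTc_0$. Since $\partial_tZ_j\le CF_j$, we can fix $c_0$ so small that
\[
Z_j(s,y)\ge\theta/2\qquad\text{for all }s\in[t-2\tau,t].
\]

Next, \eqref{eq:cacc0} for $u_+$ gives $\fint_Q|\nabla u_+|^p\le C(k/\rho)^p$. The constant does not depend on $T$, because $T\ge1$. Hence there is $s\in[t-\frac74\tau,t-\frac54\tau]$ with $u(s)\in W^{1,p}(B_\rho(x))$ and
\begin{equation}\label{eq:L}
r_j\fint_{B_{4r_j}(y)}|\nabla u_+(s)|\le Lk,\qquad L=L(n,p,\Lambda).
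\end{equation}
Apply Lemma \ref{lem:thick} to $h=(1-u_+(s)/k)_+$. It shows that $u_+(s)<k$ on a proportion at least $2^{-n}\alpha$ of $B_\rho(x)$. Lemma \ref{lem:exp} for $V=2k-u_+$ now proves \eqref{eq:decay}.

\smallskip
\emph{Step 2: points of $E$ have few thick indices.} Let $k_i=(1-\sigma/2)^iM$, and let $i_*$ be the first index with $k_{i_*}\le\delta/2$. Then $i_*\le C(1+\log(M/\delta))$. Let $\ell$ be the least integer with $4^\ell\ge6K$.

Suppose that at least $\ell i_*$ indices are thick at $z$. Choose thick indices $j_0<\dots<j_{i_*-1}$ with gaps at least $\ell$. The hypothesis of \eqref{eq:decay} holds for $k=k_0$ and $j=j_0$. Since $k_{i+1}\ge k_i/2$, we have
\[
Q^{k_i}_{3r_j}(z)\supset Q^{k_{i+1}}_{r_j}(z)\supset Q^{k_{i+1}}_{6Kr_{j'}}(z)\qquad\text{for }j'\ge j+\ell .
\]
So \eqref{eq:decay} can be applied $i_*$ times in succession. It gives $u\le\delta$ in $Q^{k_{i_*}}_{r_j}(z)$ with $j=j_{i_*-1}$. This cylinder contains $Q_r(z)$, and thus $z\notin E$.

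\smallskip
\emph{Step 3: conclusion.} Let $I=I_{4^{-p}}(0)$. Proposition \ref{prop:lyap} and \eqref{eq:cacc0} give
\[
\int_{B_{1/3}}\int_I dD_0\,dx\le C\sup Y_0+2C_1\int_{I\times B_{1/3}}F_0\le C .
\]
On the other hand, $D_N\ge c\,r_N^{-n}\mathfrak m_r(dt\times B_{r_N}(x))$ by H\"older's inequality. The kernels of the $P_j$ are symmetric, so Fubini's theorem yields
\[
\int_{B_{1/3}}\int_I dD_0\,dx\ge c\int_E\Psi\,d\mathfrak m_r .
\]
Here $\Psi(t,x)$ is the average of $\prod_{j<N}\psi_j(t,x_j)$ over all chains with $x_N\in B_{r_N}(x)$ and $x_j\in B_{r_j}(x_{j+1})$. Every such chain has $x_j\in B_{2r_j}(x)$, and in particular $x_0\in B_{1/3}$. Thus $\psi_j(t,x_j)\ge2$ if $j$ is not thick at $(t,x)$, while $\psi_j\ge\kappa$ always. By Step 2,
\[
\Psi\ge2^N(\kappa/2)^{\ell i_*}\ge c\,r^{-1/2}(\delta/M)^\gamma\qquad\text{on }E,
\]
and the proposition follows.
\end{proof}

We call a cylinder \emph{$\delta$-mixed} if both $\sup u_+$ and $\sup u_-$ over it exceed $\delta$. Up to an exchange of phases, Proposition \ref{prop:basic} applies to every cylinder that is not $m$-mixed. It remains to count the mixed cylinders. The supremum estimate shows that each of them carries a definite amount of flux.

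\begin{lemma}\label{lem:mixed}
Let $u$ be a solution in $Q_{3r}$ with $|u|\le M$. If $Q_r$ is $\delta$-mixed and $\delta\le1$, then
\[
\mathfrak m_r(Q_{3r})\ge c(\delta/M)^\gamma r^n .
\]
\end{lemma}

\begin{proof}
Take $r=1$ and $k=\delta/C_0$. For each sign there is $z\in Q_1$ such that $\sup u_\pm>C_0k$ over $Q^k_{k/2}(z)$. Since $Q^k_k(z)\subset Q_2$, Lemma \ref{lem:sup} gives $\int_{Q_2}u_\pm^p\ge c\delta^{n+p+2}$. Using $|u|\le M$, we obtain
\[
c(\delta/M)^\gamma\le|\{u>0\}\cap Q_2|\int_{Q_2}u_-\le\int_{Q_2}\int_{Q_2}|u_-(z)-u_-(z')|\,dz\,dz' .
\]
By Poincar\'e's inequality on time slices and \eqref{eq:slices}, the right-hand side is at most
\[
C\int_{Q_3}|\nabla u_-|+C\,\mathfrak m_1(Q_3)\le C\,\mathfrak m_1(Q_3)^{1/(p-1)}+C\,\mathfrak m_1(Q_3).\qedhere
\]
\end{proof}

For the rest of the paper, $u$ is a solution in $Q_8$ with $|u|\le M$. For dyadic $r\le1$, let $\mathcal M(\delta,r)$ be the set of $z\in Q_2$ for which $Q_r(z)$ is $\delta$-mixed. Let $\mathcal N(\delta,r)$ be the largest number of disjoint cylinders $Q_r(z)$ with centres in $\mathcal M(\delta,r)$. Then $\mathcal M(\delta,r)$ is covered by $\mathcal N(\delta,r)$ cylinders of radius $2r$ with centres in $Q_2$. Put
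\[
\mathcal A(\delta)=1+\sup_r r^{n-1/4}\mathcal N(\delta,r).
\]

\begin{lemma}\label{lem:start}
For $\delta\le1$, the number $\mathcal A(\delta)$ is bounded in terms of $n,p,\Lambda,M$ and $\delta$.
\end{lemma}

\begin{proof}
Take $\sigma,K$ from Lemma \ref{lem:exp} with $\alpha=1/2$. Let $z\in Q_2$, and let $M_i^\pm$ be the supremum of $u_\pm$ over $Q^\delta_{\rho_i}(z)$, where $\rho_i=\delta(2K)^{-i}$. Suppose that $M_i^+$ and $M_i^-$ both exceed $\delta$. At any time, one of the functions $u_\pm$ vanishes on at least half of $B_{\rho_i/K}(x)$. Lemma \ref{lem:exp}, applied with $k=\delta$ to the corresponding $V=M_i^\pm-u_\pm$, gives
\[
M_{i+1}^++M_{i+1}^-\le M_i^++M_i^--\sigma\delta .
\]
This can happen at most $2M/(\sigma\delta)$ times. As $Q_r\subset Q^\delta_r$, there is $r_*=r_*(n,p,\Lambda,M,\delta)>0$ such that $\mathcal N(\delta,r)=0$ for $r\le r_*$. For larger $r$ we use $\mathcal N(\delta,r)\le Cr^{-n-p}$.
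\end{proof}

We need a bound that is polynomial in $1/\delta$. It comes from the following recursion.

\begin{proposition}\label{prop:count}
If \eqref{eq:gap} holds, then $\mathcal A(\delta)\le C(M/\delta)^\gamma\mathcal A(m)$. Moreover, for $\delta\le c_0$ and dyadic $r\le2^{-6}$,
\begin{equation}\label{eq:mulevel}
\mu\Big(\Big\{z\in Q_2:\sup_{Q_r(z)}|u|>\delta\Big\}\Big)\le C\Big(\frac M\delta\Big)^\gamma\mathcal A(\delta)\,r^{1/4}.
\end{equation}
\end{proposition}

\begin{proof}
For dyadic $R\le1$, let $\Omega_R$ be the set of $z\in Q_2$ for which $R$ is the largest dyadic radius in $(0,1]$ such that $Q_R(z)$ is not $m$-mixed. If $R<1$, then $\Omega_R\subset\mathcal M(m,2R)$. Hence a maximal $R/8$-separated subset $\{z_{R,i}\}_i$ of $\Omega_R$ has at most $C\mathcal A(m)R^{1/4-n}$ points. This is also true for $R=1$. For dyadic $r\le2^{-6}$ we obtain
\begin{gather}
Q_2\subset\mathcal M(m,32r)\cup\bigcup_{R\ge32r}\bigcup_iQ_{R/8}(z_{R,i}),\label{eq:cover}\\
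\sum_{R\ge32r}\sum_iR^n(r/R)^{1/2}\le C\mathcal A(m)\,r^{1/4}.\label{eq:sum}
\end{gather}
When working in a fixed $Q_R(z_{R,i})$ we may assume that $u\ge-m$ there. Indeed, exchanging the phases changes neither $\mu$, nor $|u|$, nor the mixed cylinders.

Consider a disjoint family of $\delta$-mixed cylinders $Q_r(z)$ with centres in $Q_2$. At most $C\mathcal A(m)r^{1/4-n}$ of the centres lie in $\mathcal M(m,32r)$. For the centres in a fixed $Q_{R/8}(z_{R,i})$ with $R\ge32r$, the cylinders $Q_{3r}(z)$ have bounded overlap. They lie in the set $E$ of Proposition \ref{prop:basic}, formed in $Q_R(z_{R,i})$ with radius $4r$. By Lemma \ref{lem:mixed}, their number is at most
\[
C(M/\delta)^\gamma r^{-n}R^n(r/R)^{1/2}.
\]
Summing with \eqref{eq:sum} gives $\mathcal N(\delta,r)\le C(M/\delta)^\gamma\mathcal A(m)r^{1/4-n}$. For $r>2^{-6}$ this bound is trivial, so the first claim follows.

For \eqref{eq:mulevel} we use \eqref{eq:cover} with $m=\delta$, which is allowed by \eqref{eq:gap}. By \eqref{eq:mubound},
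\[
\mu(\mathcal M(\delta,32r))\le CM^{p-1}\mathcal A(\delta)r^{1/4}.
\]
If $u\ge-\delta$ in $Q_R(z_{R,i})$ and $z\in Q_{R/8}(z_{R,i})$, then $\sup_{Q_r(z)}|u|>\delta$ implies $\sup_{Q_r(z)}u>\delta$. Proposition \ref{prop:basic} and \eqref{eq:sum} therefore bound the remaining part.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flux}]
Let $\delta_0=c_0^{p/2}$ and $\delta_{k+1}=\delta_k^{1+1/p}$. The pair $(\delta,m)=(\delta_{k+1},\delta_k)$ satisfies \eqref{eq:gap}, because
\[
\delta_k^{p-1}\delta_{k+1}^{2-p}=\delta_k^{2/p}\le c_0 .
\]
Summing a geometric series gives $\prod_{i\le k}\delta_i\ge\delta_k^{p+1}$. Since $\delta_k$ decays doubly exponentially, we also have $(CM^\gamma)^k\le C_M/\delta_k$. Lemma \ref{lem:start} for $\delta_0$ and Proposition \ref{prop:count} thus give $\mathcal A(\delta_k)\le C_M\delta_k^{-\gamma}$, with $\gamma$ independent of $M$.

For every $\delta\le\delta_0$ there is $k$ with $\delta^2\le\delta_k\le\delta$. Rounding $r$ up to a dyadic number, and using \eqref{eq:mubound} if $r$ is not small, we conclude from \eqref{eq:mulevel} that
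\[
\mu\Big(\Big\{z\in Q_2:\sup_{Q_r(z)}|u|>\delta\Big\}\Big)\le C_M\delta^{-\gamma}r^{1/4}\qquad\text{for all }\delta,r\in(0,1].
\]
So the integral in \eqref{eq:goal1} is at most $C_M(\delta+\delta^{-\gamma}r^{1/4})$. We choose $\delta=r^\beta$ with $\beta=1/(4\gamma+4)$.
\end{proof}

\section{A stopping time argument}

Let $w$ be either $u_+$ or $u_-$. For a fixed $\lambda>0$ we use the cylinders
\[
S_r(z)=Q_r^{\lambda r}(z)=I_{\lambda^{2-p}r^2}(t)\times B_r(x),
\]
which are again the balls of a doubling metric. The following alternative replaces the reverse H\"older inequality.

\begin{proposition}\label{prop:alt}
There is $\epsilon_0=\epsilon_0(n,p,\Lambda)\in(0,1)$ with the following property. If $S_{8r}\subset Q_8$ and
\[
\fint_{S_{8r}}|\nabla w|^p\le\lambda^p=\fint_{S_r}|\nabla w|^p,
\]
then
\[
\epsilon_0\lambda^p|S_r|\le\lambda^p\big|\{|\nabla w|>\epsilon_0\lambda\}\cap S_{8r}\big|+\mu(S_{8r})\sup_{S_{8r}}w .
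\]
\end{proposition}

\begin{proof}
We use only \eqref{eq:cacc} and \eqref{eq:slices}. These are invariant when $w$ is replaced by $(\lambda r)^{-1}w(\lambda^{2-p}r^2t,rx)$ and $\mu$ by its image divided by $\lambda r^{n+1}$. So is the claim, and we may assume $\lambda=r=1$.

Suppose that the claim fails. Write $o(1)$ for quantities that tend to zero with $\epsilon_0$, at a rate depending only on $n,p,\Lambda$. With $W=\sup_{S_8}w$, H\"older's inequality gives
\[
\int_{S_8}\big(|\nabla w|+|\nabla w|^{p-1}\big)=o(1),\qquad W\mu(S_8)=o(1).
\]
Let $g(t)$ be the mean of $w(t)$ with respect to a fixed smooth probability density supported in $B_4$. The oscillation of $g$ on $I_{16}$ is at most $W$. By \eqref{eq:slices} it is also at most $o(1)+C\mu(S_8)$. Since $\min\{W,\mu(S_8)\}=o(1)$, the oscillation is $o(1)$.

Put $k=g(0)\in[0,W]$. Poincar\'e's inequality on time slices yields
\[
\int_{S_4}|w-k|=o(1),\qquad\int_{S_4}|w-k|^p\le C .
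\]
By \eqref{eq:cacc} we get $\sup_{t\in I_4}\int_{B_2}|w(t)-k|^2\le C$. The Gagliardo--Nirenberg inequality then bounds $\int_{S_2}|w-k|^{p(n+2)/n}$ by $C$, and interpolation gives $\int_{S_2}|w-k|^p=o(1)$. Since $p\ge2$, a second application of \eqref{eq:cacc} shows that $\int_{S_1}|\nabla w|^p=o(1)$. This is impossible if $\epsilon_0$ is small.
\end{proof}

Define
\[
\Phi(\lambda,R)=\int_{Q_R\cap\{|\nabla w|>\lambda\}}|\nabla w|^p .
\]

\begin{proposition}\label{prop:level}
There are $C_2,C_3\ge1$, depending only on $n,p,\Lambda$, with the following property. If $R\ge1$ and $R+h\le2$, where $h=80C_2M/\lambda$, then
\[
\Phi(\lambda,R)\le C_3\lambda^p\big|\{|\nabla w|>\epsilon_0\lambda\}\cap Q_{R+h}\big|+C_M\lambda^{-\beta}.
\]
\end{proposition}

\begin{proof}
Put $r_\lambda=C_2M/\lambda$. Since $\lambda h\ge1$, we have $S_h(z)\subset Q_h(z)$ for all $z$. By \eqref{eq:cacc0}, if $C_2$ is large, then for $z\in Q_R$ and $r_\lambda\le r\le40r_\lambda$,
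\[
\fint_{S_r(z)}|\nabla w|^p\le C\Big(\frac{M^p}{r^p}+\lambda^{p-2}\frac{M^2}{r^2}\Big)<\lambda^p .
\]
By Lebesgue's theorem, for almost every $z\in Q_R$ with $|\nabla w(z)|>\lambda$ there is a largest $r_z\in(0,r_\lambda)$ at which this mean equals $\lambda^p$. The mean is at most $\lambda^p$ for $r_z\le r\le40r_z$.

Vitali's lemma provides disjoint cylinders $S^i=S_{8r_{z_i}}(z_i)\subset Q_{R+h}$ such that the cylinders $S_{40r_{z_i}}(z_i)$ cover all these points. We have $S^i\subset Q_h(z)$ for each $z\in S^i$. Therefore Proposition \ref{prop:alt} gives
\[
\Phi(\lambda,R)\le C\lambda^p\sum_i|S^i|\le C\lambda^p\big|\{|\nabla w|>\epsilon_0\lambda\}\cap Q_{R+h}\big|+C\int_{Q_2}\sup_{Q_h(z)}|u|\,d\mu(z).
\]
The last term is at most $C_M\lambda^{-\beta}$ by \eqref{eq:goal1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We use hole filling on the level sets. Let $\Gamma=(2C_3)^{1/p}$. In the setting of Proposition \ref{prop:level}, put $X=\Phi(\Gamma\lambda,R)$ and $X'=\Phi(\epsilon_0\lambda,R+h)$. Splitting off the set $\{|\nabla w|>\Gamma\lambda\}\cap Q_R$, we get
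\[
\lambda^p\big|\{|\nabla w|>\epsilon_0\lambda\}\cap Q_{R+h}\big|\le\Gamma^{-p}X+\epsilon_0^{-p}(X'-X).
\]
Hence $X\le\frac12X+C_3\epsilon_0^{-p}(X'-X)+C_M\lambda^{-\beta}$. It follows that
\[
X\le\vartheta X'+C_M\lambda^{-\beta}\qquad\text{with }\vartheta=\vartheta(n,p,\Lambda)<1 .
\]

Let $b=\Gamma/\epsilon_0$ and $\lambda_i=b^i\lambda_0$. Let $R_0=2$ and $R_{i+1}=R_i-80C_2M\epsilon_0/\lambda_i$. We choose $\lambda_0=CM$ so large that all $R_i\ge1$. Taking $\lambda=\lambda_i/\epsilon_0$ above gives
\[
\Phi(\lambda_{i+1},R_{i+1})\le\vartheta\,\Phi(\lambda_i,R_i)+C_Mb^{-i\beta}.
\]
Moreover, $\int_{Q_2}|\nabla w|^p\le C_M$ by \eqref{eq:cacc0}. Choose $\epsilon=\epsilon(n,p,\Lambda)>0$ with $b^{-2\epsilon}>\max\{\vartheta,b^{-\beta}\}$. Then $\Phi(\lambda,1)\le C_M\min\{1,\lambda^{-2\epsilon}\}$ for all $\lambda>0$, and
\[
\int_{Q_1}|\nabla w|^{p+\epsilon}=\epsilon\int_0^\infty\lambda^{\epsilon-1}\Phi(\lambda,1)\,d\lambda\le C_M .
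\]
Adding the estimates for $u_+$ and $u_-$ proves \eqref{eq:goal2}.
\end{proof}

\begin{remark}
Since $\epsilon$ does not depend on $\nu$ or $M$, the result extends to several phases. Consider the enthalpy $B(u)+\sum_i\nu_iH(u-s_i)$, with $B$ increasing and bi-Lipschitz and with finitely many jumps $\nu_i>0$. Near any point, a continuous solution meets at most one of the levels $s_i$. So $B(u)$ minus a suitable constant is locally a solution in the sense of Section \ref{sec:solutions}. Hence $\nabla u\in L^{p+\epsilon}_{loc}$, with $\epsilon$ independent of the number, position and size of the jumps. For the continuity of solutions in this setting, see \cite{GL}.
\end{remark}

\end{document}
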